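# The rate of the inviscid limit in Yudovich's classes: optimal for short times, and no power law in general

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the $L^2$ distance between planar Navier–Stokes and Euler flows whose common initial vorticity lies in one of Yudovich's uniqueness classes. For bounded vorticity we prove the optimal rate $\sqrt{\nu t}$ on a time interval independent of $\nu$, and for all times if the vorticity is continuous and vanishes at infinity. We give versions for unbounded vorticity. We then show that for general bounded vorticity the rate $\sqrt\nu$ fails at later times: the best exponent on $[0,T]$ is $O(1/T)$. In every unbounded Yudovich class, no power of $\nu$ is a valid rate on any time interval.

## 1. Introduction

Let $u^\nu$ and $u$ solve the unforced Navier–Stokes and Euler equations in $\mathbb R^2$ with the same datum $u_0$. Their vorticities are $\omega^\nu$ and $\omega$. As in Kelliher [K], $u_0$ is a divergence-free $L^2$ perturbation of a smooth stationary radial vortex (possibly zero), and
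$$\|\omega_0\|_p\le\theta(p)\quad(2\le p<\infty),\qquad \int_0^1\frac{ds}{\inf_{p\ge2}p\,\theta(p)\,s^{1-1/p}}=\infty. \tag{H}$$
A continuous positive $\theta$ satisfying the second condition is called *admissible*. Constants and $\log p$ are examples. Put
$$E_T(\nu)=\sup_{0\le t\le T}\|u^\nu(t)-u(t)\|_2 .$$

### Previous results

The main theorem of [K] says that under (H) the solutions are unique and $E_T(\nu)\to0$, with a bound given by Osgood's lemma. Radke [R] recently extended the convergence to uniformly local spaces.

For bounded vorticity, Chemin [Ch] obtained the rate $\nu^{\frac12e^{-CT}}$. The best general bound, for $\omega_0\in L^1\cap L^\infty$, is Seis's $(\nu/|\log\nu|)^{\frac12e^{-CT}}$. Seis [S] records the expectation that the true order is $\sqrt\nu$.

Exponents of at least $1/2$ are known when the Euler velocity is Lipschitz [CW, AD]. For certain BMO-type classes, Bernicot, Elgindi and Keraani [BEK] obtain the exponent $\frac12\exp(1-e^{CT})$, and exponents just below $1/2$ in a smaller class. Strong convergence of the vorticity is proved in [CDE, CCS].

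In the other direction, He, Huang and Yang [HHY] construct flows that separate at times of order $\log(1/\nu)$. I know of no earlier example under (H) that converges more slowly than $\sqrt\nu$ on a fixed time interval.

### New results

For $0<\nu\le1/e$ set
$$q=4\log(1/\nu),\qquad \Theta_\nu=\max_{2\le p\le q}\|\omega_0\|_p .$$

**Theorem 1.** There is an absolute constant $c>0$ such that the following hold under (H), with $C$ independent of $\nu$ and $t$.

(a) $\|u^\nu(t)-u(t)\|_2\le C\sqrt{\nu t}$ for $0\le t\le c/\Theta_\nu$.

(b) If $\omega_0$ is bounded, the same estimate holds on $[0,T]$ whenever $T\operatorname{dist}_{L^\infty}(\omega_0,C_c^\infty)<c$. In particular it holds for $T<c/\|\omega_0\|_\infty$, and for every $T$ if $\omega_0\in C_0(\mathbb R^2)$.

(c) Suppose that $T\sup_{t\le T}\|\omega(t)\|_{BMO}\le c$, or that $\omega(t)$ has vanishing mean oscillation uniformly in $t\le T$. Then $\|u^\nu(t)-u(t)\|_2\le C\sqrt{\nu t}\,e^{Ct\Theta_\nu}$ on $[0,T]$.

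For an unbounded example, let $\omega_0$ be a finite linear combination, with integral zero, of translates of $\log(1+\log^+(1/|x|))$. By [BEK], the mean oscillation of $\omega(t)$ on discs of small radius $r$ is $O(|\log r|^{-1/2})$, locally uniformly in time. So (c) gives the rate $\sqrt{\nu t}\,|\log\nu|^{Ct}$ on every bounded interval.

The rate in (b) is optimal. Take $u_0=n^{-1}\phi(|x|)\sin(n|x|)\,x^\perp$ with $0\ne\phi\in C_c^\infty(1,2)$ and $n=(\nu t)^{-1/2}$ large. The vorticity is bounded uniformly in $n$, while $u=u_0$ and $u^\nu=e^{\nu t\Delta}u_0$ differ by an amount comparable to $\sqrt{\nu t}$. By the uniform boundedness principle, no prescribed rate $o(\sqrt\nu)$ holds for all continuous radial data.

The second theorem shows that the time restrictions cannot be removed. Call a function *odd–odd* if it is odd in each coordinate. Let $\mathcal K_\theta$ be the set of odd–odd $\omega_0$ supported in the closed unit disc with $\|\omega_0\|_p\le\theta(p)$ for all $p\ge2$. It is a complete metric space for the $L^2$ distance.

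**Theorem 2.** Let $\theta$ be admissible and nondecreasing, and let $A=\lim_{p\to\infty}\theta(p)\in(0,\infty]$. For every $\omega_0$ in a residual subset of $\mathcal K_\theta$,
$$\limsup_{\nu\to0}\nu^{-\alpha}E_T(\nu)=\infty\qquad\text{for all }T>0,\ 0<\alpha\le1\text{ with }\alpha AT>1000 .$$

For vorticity bounded by $A$, the expected rate $\sqrt\nu$ is therefore true for $T<c/A$ and false in general for $T>2000/A$. The decay of Chemin's exponent to zero is a real phenomenon. If $\theta$ is unbounded, however slowly it grows, Kelliher's theorem admits no algebraic rate on any time interval. For bounded vorticity and large $T$, I do not determine where the best exponent lies between $\frac12e^{-CT}$ and $C/T$.

### Standard facts

Under (H) we use the following; see [K].

- $\|\omega(t)\|_p,\|\omega^\nu(t)\|_p\le\|\omega_0\|_p$, and $\|\nabla u\|_p\le Cp\|\omega\|_p$ for $p\ge2$.
- On bounded time intervals and for $\nu\le1$, the velocities are uniformly bounded and $u^\nu-u$ is bounded in $L^2$.
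- For fixed $\theta$ and $\nu$, the energy–Osgood estimate makes both solutions continuous functions of $u_0$, from $L^2$ to $L^\infty_tL^2$.

By Morrey's inequality and (H), the velocities have an Osgood modulus of continuity. Their flows are therefore area-preserving homeomorphisms. We write $K(x)=x^\perp/(2\pi|x|^2)$.

## 2. Proof of Theorem 1

We use the stochastic Lagrangian representation [CI, CCS] and the maximal-function method of Crippa and De Lellis [CD]. For linear transport, exponential integrability of $\nabla u$ can be paid for by a loss of integrability [CDE, BN]. We apply this idea to the nonlinear stability problem.

**Proposition 3.** There is an absolute $c_0>0$ with the following property. Suppose $T\le\bar T$ and
$$\|\nabla u(t)\|_r\le c_0r/T+B\qquad(0\le t\le T,\ 2\le r\le q).\tag{1}$$
Then $\|u^\nu(t)-u(t)\|_2\le C\sqrt{\nu t}\,e^{Ct\Theta_\nu}$ on $[0,T]$, where $C=C(u_0,B,\bar T)$.

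*Proof.* Put $w=u^\nu-u$. Let $X_t$ be the flow of $u$, let $W_t$ be a planar Brownian motion, and let
$$Y_t(a)=a+\int_0^tu^\nu(\tau,Y_\tau(a))\,d\tau+\sqrt{2\nu}\,W_t .$$
Both maps preserve area, and $\omega(t)=\omega_0\circ X_t^{-1}$, $\omega^\nu(t)=\mathbb E[\omega_0\circ Y_t^{-1}]$. Define
$$Z=|Y_t-X_t-\sqrt{2\nu}\,W_t|,\qquad\text{so that }Z\le Ct .$$

We need two elementary tools. With $M$ the maximal operator, continuous Sobolev functions satisfy
$$|\phi(x)-\phi(y)|\le C|x-y|\big(M|\nabla\phi|(x)+M|\nabla\phi|(y)\big).\tag{2}$$
Also, if $\|F\|_q\le\Lambda$, then $\{|F|>e\Lambda\}$ has area at most $e^{-q}=\nu^4$. Hence
$$\|F1_{\{|F|>e\Lambda\}}\|_p\le\sqrt\nu\,\|F\|_8\qquad(2\le p\le4).\tag{3}$$

*Velocity in terms of displacement.* For $\phi\in C_c^\infty$ and $2\le p\le4$, (2) gives
$$\Big|\int w\cdot\nabla^\perp\phi\Big|=\Big|\mathbb E\int\omega_0\,(\phi(Y_t)-\phi(X_t))\Big|\le C\|\nabla\phi\|_{p'}\,\mathbb E\|\omega_0(Y_t-X_t)\|_p .$$
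Since $w$ is divergence free, duality and (3) with $F=\omega_0$ yield
$$\|w(t)\|_p\le C\Theta_\nu\,\mathbb E\|Z(t)\|_p+C\sqrt{\nu t}.\tag{4}$$

*Displacement in terms of velocity.* Let $g=C(M|\nabla u|(X_t)+M|\nabla u|(Y_t))$. By (2),
$$\partial_tZ\le gZ+g\sqrt{2\nu}\,|W_t|+|w(t,Y_t)| .$$
For each Brownian path, $\|g\|_r\le G(r):=C_1(c_0r/T+B)$ for $2\le r\le q$, with $C_1$ absolute. Moreover $\|g\|_2+\|g\|_8\le C(u_0)$.

Put $\bar g=g1_{\{g\le eG(q)\}}$. By interpolation, $\|\bar g\|_r\le eG(r)$ for *all* $r\ge2$. By (3) and $Z\le Ct$, we have $\partial_tZ\le\bar gZ+f$ with $f\ge0$ and
$$\mathbb E\|f(t)\|_p\le\|w(t)\|_p+C\sqrt{\nu t}\qquad(2\le p\le4).\tag{5}$$
Thus
$$Z(t)\le\int_0^te^{\Gamma(\tau,t)}f(\tau)\,d\tau,\qquad \Gamma(\tau,t)=\int_\tau^t\bar g .$$

Take $c_0=1/(16eC_1)$ and $r=4T/(t-\tau)$. For integers $k\ge1$ we have $\|\Gamma\|_{kr}\le(k+B')/4$, where $B'=4eC_1B\bar T$. Therefore
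$$\|e^\Gamma-1\|_r\le\sum_{k\ge1}\frac{(k+B')^k}{4^kk!}\le e^{B'}\sum_{k\ge1}(e/4)^k\le C.\tag{6}$$

*Closing the estimate.* Define
$$\frac1{p(t)}=\frac14+\frac t{4T},\qquad \mathcal N(t)=\sup_{2\le p\le p(t)}\|w(t)\|_p .$$
If $2\le p\le p(t)$ and $1/\tilde p=1/p-1/r$, then $2\le\tilde p\le p(\tau)$. By (6) and Hölder's inequality, $\|e^\Gamma f\|_p\le\|f\|_p+C\|f\|_{\tilde p}$. Now (4) and (5) give
$$\mathcal N(t)\le C\sqrt{\nu t}+C\Theta_\nu\int_0^t\big(\mathcal N(\tau)+\sqrt{\nu\tau}\big)\,d\tau .$$
Since $\mathcal N$ is bounded, Gronwall's lemma finishes the proof. ∎

*Proof of Theorem 1.* For (a), we have $\|\nabla u\|_r\le Cr\Theta_\nu$ for $r\le q$. Apply Proposition 3 with $T=c/\Theta_\nu$, $B=0$ and $\bar T=c/\|\omega_0\|_2$.

For (b) and (c), recall the consequence $\|F\|_r\le C(\|F\|_2+r\|F\|_{BMO})$, $r\ge2$, of the John–Nirenberg inequality (see [BEK, §2]). By Calderón–Zygmund theory, (1) therefore holds, with $B$ independent of $\nu$, whenever $\omega=\omega^1+\omega^2$ on $[0,T]$, where $\omega^1$ is bounded in $L^2\cap C^\sigma$ for some $\sigma>0$ and $T\|\omega^2\|_{BMO}$ is below an absolute constant.

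In (b), take $\omega^1=\phi\circ X_t^{-1}$, where $\phi\in C_c^\infty$ and $\|\omega_0-\phi\|_\infty<c/T$. The inverse flow is Hölder continuous, and $\Theta_\nu$ is bounded. In (c), take $\omega^1=0$ in the first case and a sufficiently fine mollification of $\omega$ in the second. ∎

## 3. Reduction of Theorem 2 to an inviscid construction

Let $Q$ be the open first quadrant and $B_r$ the disc of radius $r$ about the origin. Section 4 constructs Euler flows in which the part of the vorticity above level $1$ is initially very rough and later smooth.

**Proposition 4.** Let $N\ge1$ be an integer. Let $\bar\omega$ be odd–odd and supported in $\overline{B_1}$, with $|\bar\omega|\le1$ and $\bar\omega=-1$ on $Q\cap B_{r_0}$ for some $r_0>0$. There is $T_N\in[1,8N]$ such that, for every large $\ell$, some odd–odd Euler solution $\omega$ and the function $f=(\omega-1)_+$ satisfy:

1. $\omega(0)=\bar\omega$ outside $B_{r_0}$, and $|\omega|\le1+e^{-\ell}$;
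2. $f(T_N)\in C_c^\infty$ and $\|\nabla f(T_N)\|_2\le1$;
3. $\|f(0,\cdot+h)-f(0)\|_2^2\ge e^{-230\ell}$ for some $h$ with $|h|\le e^{-2N\ell}$.

The essential point is that $230$ does not depend on $N$.

**Lemma 5.** For this solution and $\nu=e^{-2N\ell}$, we have $\|u^\nu(T_N)-u(T_N)\|_2\ge c\,\nu^{115/N}$.

*Proof.* Write $T=T_N$. Let $g$ solve $\partial_tg+u^\nu\cdot\nabla g=\nu\Delta g$ with $g(0)=f(0)$. The maximum principle gives $\omega^\nu\le1+g$. Also $f\omega=f(1+f)$ and $\|f(T)\|_2=\|f(0)\|_2$. So at time $T$,
$$\|u^\nu-u\|_2\ge\int f(\omega-\omega^\nu)\ge\int f(f-g)\ge\frac{\|f\|_2^2-\|g\|_2^2}2=\nu\int_0^T\|\nabla g\|_2^2\,dt .$$

The difference $g_h=g(\cdot+h)-g$ solves the same equation with source $-(u^\nu(\cdot+h)-u^\nu)\cdot\nabla g(\cdot+h)$. The velocity is bounded by an absolute constant, and $\|g_h\|_2\le|h|\|\nabla g\|_2$. The energy identity for $g_h$ gives, for almost every $t\le T$,
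$$\|g_h(0)\|_2^2\le|h|^2\|\nabla g(t)\|_2^2+C(\nu+|h|)\int_0^T\|\nabla g\|_2^2 .$$
Average over $t$ and use $|h|\le\nu\le1$. This gives $e^{-230\ell}\le C\nu\int_0^T\|\nabla g\|_2^2$. ∎

*Proof of Theorem 2.* By monotonicity it suffices to treat rational $T$ and $\alpha$ with $\alpha AT>1000$. Elements of $\mathcal K_\theta$ have mean zero and a common compact support, so convergence in $\mathcal K_\theta$ implies $L^2$ convergence of the velocities. Hence the sets
$$\mathcal F_n=\{\omega_0\in\mathcal K_\theta:\ E_T(\nu)\le n\nu^\alpha\text{ for all }0<\nu\le1\}$$
are closed. Since $E_T$ is bounded, their union contains every datum for which the limsup is finite. By Baire's theorem it remains to show that each $\mathcal F_n$ has empty interior.

Fix $\omega_0\in\mathcal K_\theta$ and a small $\varepsilon>0$. Choose an integer $N$ with $115/\alpha<N\le116/\alpha$; then $8N<AT$. Choose $A'<A''<A$ such that $A'T\ge8N$ and the truncation $\hat\omega$ of $(1-\varepsilon)\omega_0$ at heights $\pm A'$ is within $\varepsilon$ of $(1-\varepsilon)\omega_0$ in $L^2$.

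Let $\bar\omega=\hat\omega/A'$ outside $B_{r_0}$ and $\bar\omega=-\operatorname{sgn}(x_1x_2)$ inside. Apply Proposition 4 and set $\tilde\omega_0=A'\omega(0)$. For large $\ell$, $|\tilde\omega_0|\le A''$, so
$$\|\tilde\omega_0\|_p\le\min\big\{A''\pi^{1/p},\ (1-\varepsilon)\theta(p)+A''(\pi r_0^2)^{1/p}\big\}.$$
The first expression is at most $\theta(p)$ for large $p$. The second is at most $\theta(p)$ on the remaining bounded range if $r_0$ is small. Thus $\tilde\omega_0\in\mathcal K_\theta$, and it is as close to $\omega_0$ as we wish, uniformly in large $\ell$.

After rescaling time by $A'$, Lemma 5 gives $E_T(A'\nu)\ge cA'\nu^{115/N}$ for this datum at $\nu=e^{-2N\ell}$. Since $115/N<\alpha$, we have $\tilde\omega_0\notin\mathcal F_n$ for large $\ell$. ∎

## 4. Proof of Proposition 4

The vorticity has three parts.

- A *background* of size one creates an oscillating strain of size $\ell$ near a point moving on the $x_1$-axis. In coordinates that follow this strain, the ambient shear becomes enormous once per period.
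- Between these episodes, weak *waves* give transverse kicks. The result resembles $N$ iterates of Chirikov's standard map.
- A much weaker *tracer* records the stretching.

The expansion (8) below is of the type used in [BC, KS].

### 4.1. Notation

The notation of this section is independent of Section 2. Put $\mu=2/\pi$ and $\eta=1/(100N)$, and define $\rho\in(0,1)$ by $1-\cos\rho=10\eta$. For $1\le j\le N$ let
$$t_j=(2j-1)\pi,\qquad I_j=[t_j-\rho,t_j+\rho],\qquad T_j=2\pi j+\rho .$$
Set $T_0=0$, $T=T_N$, and
$$\delta=e^{-\eta\ell},\qquad S=\delta e^{2\ell},\qquad L=\delta S,\qquad\kappa=\delta^{20},\qquad b=e^{-30\ell}.$$
Note that $e^{-\ell}\le\delta^{100}$. Constants may depend on $N$ and $r_0$, but not on $\ell$. The symbol $o(1)$ refers to $\ell\to\infty$ and is uniform in time and in the particles considered. Fix a smooth $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

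Let $\mathcal U$ be the set of $u\in C([0,T];C_0(\mathbb R^2))$ such that $u(t)=K*\omega(t)$ with $\omega(t)$ odd–odd, $\|\omega(t)\|_\infty\le2$ and $\|\omega(t)\|_1\le2\pi$. This set is closed, bounded and convex. Its elements are uniformly log-Lipschitz. Their flows preserve area and quadrants, fix the origin, and are uniformly Hölder between any two times.

Call $s=\ell^{-1}\log(1/|x|)$ the *depth* of $x$. Hölder continuity gives:
$$\text{a particle of depth }s\ge0\text{ at one time has depth at least }s/C-o(1)\text{ at all times.}\tag{7}$$

For a vorticity as above and $x$ of depth $s\ge0$,
$$K*\omega(x)=\ell\,\Sigma(s)\,(x_1,-x_2)+O(|x|),\qquad\Sigma(s)=\mu\int_0^s\!\!\int_0^{\pi/2}\omega(e^{-\ell s'}e^{i\varphi})\sin2\varphi\,d\varphi\,ds'.\tag{8}$$
Indeed, the region $|y|\le2|x|$ contributes $O(|x|)$. The remaining field vanishes at $0$ and has second derivatives $O(1/|x|)$ on $B_{|x|}$. By symmetry its gradient at $0$ is $\operatorname{diag}(\sigma,-\sigma)$, where
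$$\sigma=\frac1\pi\int_{|y|>2|x|}\frac{y_1y_2}{|y|^4}\,\omega\,dy=\ell\,\Sigma(s)+O(1).$$

### 4.2. A fixed point

Given $u\in\mathcal U$ with flow $X_t$, we define a vorticity transported by $u$. Each piece is specified in $Q$ and extended to be odd–odd.

**The background.** Let
$$m(t)=5+\tfrac14\cos t-\tfrac\pi8\sin t,\qquad\text{so that }|m-5|<\tfrac12,\quad|\dot m|<\tfrac12 .$$
Let $\omega_b$ be transported from
$$\omega_b(0,x)=\bar\omega(x)+2\max_{0\le t\le T}\chi\big(e^{\ell m(t)}|X_t(x)|\big),\qquad x\in Q .$$
Call a particle *marked* if this maximum is positive. Write $u_b=K*\omega_b$, and let $\Sigma_b(t,s)$ be the corresponding function in (8).

For fixed $\varepsilon>0$ and large $\ell$, (7) shows that particles reaching depth $\varepsilon$ start in $B_{r_0}$. Hence $|\omega_b|\le1$. In $Q$, we have $\omega_b=1$ at depths at least $m(t)$, and $\omega_b=-1$ on unmarked particles of depth at least $\varepsilon$.

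We have $|u(x)|\le C\ell|x|$ for $|x|\ge e^{-9\ell/2}$. So a marked particle lies within $Ce^{-9\ell/2}$ of the origin at one of $O(\ell)$ equally spaced times. The marked set therefore has area at most $C\ell e^{-9\ell}$, and contributes $o(1)$ to $\Sigma_b(t,s)$ when $s\le9/2-\varepsilon$. Since $\varepsilon$ is arbitrary and $|\partial_s\Sigma_b|\le\mu$, we obtain, uniformly in $u$,
$$\begin{aligned}\Sigma_b&=-\mu s+o(1)&&(0\le s\le9/2),\\ \Sigma_b&\le-2&&(4\le s\le11/2),\\ |\Sigma_b-\mu(s-10)|&\le\mu+o(1)&&(s\ge11/2).\end{aligned}\tag{9}$$

**A moving frame.** Let $(\gamma(t),0)$ be the trajectory of $u_b$ with $\gamma=e^{-\ell z}$ and $z(0)=21/2$. By (8),
$$\dot z=-\Sigma_b(t,z)+O(1/\ell),\tag{10}$$
so (9) keeps $z$ in $[8,12]$.

On the disc of radius $\gamma$ about $(\gamma,0)$ we have $\omega_b=\operatorname{sgn}x_2$. Thus $H=u_b+(|x_2|,0)$ is divergence free and curl free there. By (8), $H-\ell\,\Sigma_b(t,z)(x_1,-x_2)=O(\gamma)$ on the concentric disc of radius $\gamma/2$. Symmetry and interior estimates give
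$$\nabla H(\gamma,0)=\operatorname{diag}(a,-a),\qquad a=-\ell\dot z+O(1),\qquad|\nabla^2H|\le C/\gamma,\tag{11}$$
the last bound holding on the disc of radius $\gamma/4$. Define $\beta(t)=S\exp(-2\int_0^ta)$ and coordinates $y$ by
$$x=\big(\gamma+b\beta^{-1/2}y_1,\ b\beta^{1/2}y_2\big),\qquad dx=b^2\,dy.\tag{12}$$
By (11), $e^{-4\ell}\le\beta\le e^{5\ell}$.

**Waves and tracer.** Fix $0\le\psi\in C_c^\infty(1,2)$ with $\int\psi=1$. Fix $0\le\phi\in C_c^\infty((-4,4)\times(0,4))$ with $\phi(y)=3+y_1$ on $[-2,2]\times[\frac12,3]$. The $j$th wave is the transported scalar that equals
$$-\kappa\,\chi\big(|y_1|/(4L)\big)\,\psi(y_2)\,(1+\cos y_1)\qquad\text{at time }t_j .$$
The tracer is the transported scalar that equals
$$e^{-80\ell}\phi(y_1/L,\ y_2/\delta^2)\qquad\text{at time }T .$$
These profiles are supported in $Q$, within $e^{-25\ell}$ of $(\gamma,0)$. Let $\omega'$ be the sum of the $N$ waves and the tracer. Then $|\omega'|\le C\kappa$, and $\omega'(0)$ is supported in $B_{r_0}$ by (7).

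The map $u\mapsto K*(\omega_b+\omega')$ therefore sends $\mathcal U$ into itself.

It is continuous. Uniform convergence of $u$ gives uniform convergence of the flows and their inverses. Hence $\omega_b$ converges in $C_tL^1$, and $u_b$ and $\gamma$ converge uniformly. So do $a$ and $\beta$, because $H$ is harmonic. Then $\omega'$ converges in $C_tL^1$.

Its image is relatively compact by Arzelà–Ascoli. The image fields are uniformly log-Lipschitz, their vorticities are supported in a fixed disc, and the transport equation bounds their time derivatives in $L^2$.

Schauder's theorem gives a fixed point. It is an Euler solution with bounded vorticity $\omega=\omega_b+\omega'$, and we work with it from now on.

### 4.3. The strain oscillates

At the fixed point, $\Sigma=\Sigma_b+o(1)$ at bounded depths. Fix $\varepsilon\in(0,\frac14)$ so small that, by (7), a particle of depth $\varepsilon$ never has depth $4$. Consider a particle in $Q$ that at some time has depth in $[4,m(t)-\varepsilon]$ and satisfies $\varepsilon\le x_2/x_1\le1/\varepsilon$. We claim it is unmarked if $\ell$ is large.

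Follow it forward while its depth lies in $[\varepsilon,11/2]$. There $\Sigma\le-\varepsilon/2$ by (9), so (8) makes the cone $x_2\ge\varepsilon x_1$ invariant. In this cone, $\tilde s=-\ell^{-1}\log x_2$ differs from the depth by $o(1)$, and $d\tilde s/dt=\Sigma+o(1)$. Thus $\tilde s$ decreases, and it does so at a rate at least $1>|\dot m|$ while the depth is at least $4$. The depth therefore stays below $m(t)-\varepsilon/2$. If it falls to $\varepsilon$, it cannot return to $4$. Backward in time the same argument applies with $x_1$ and $x_2$ exchanged. This proves the claim.

The angular integral in (8) for $\omega_b$ is consequently $-1+O(\varepsilon)$ at depths in $[4,m(t)-\varepsilon]$. It equals $1$ at depths at least $m(t)$. Since $\varepsilon$ is arbitrary,
$$\Sigma_b(t,s)=\mu(s-2m(t))+o(1)\qquad(s\ge11/2).$$
The function $z_*=10+\frac12\cos t$ solves $\dot z_*=-\mu(z_*-2m)$ and $z_*(0)=z(0)$. By (10), $z=z_*+o(1)$ and $\dot z=\dot z_*+o(1)$. Then (11) gives
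$$\dot\beta/\beta=-\ell\sin t+o(\ell),\qquad\beta=\delta^{1+o(1)}e^{\ell(1+\cos t)}.\tag{13}$$
We will use the following consequences.

- $\delta^{1+o(1)}\le\beta\le S\delta^{o(1)}\le e^{2\ell}$.
- $\beta\le\delta^{-9+o(1)}$ on each $I_j$, and $\beta\ge\delta^{-9+o(1)}$ off their union.
- $\beta(T_j)=S\delta^{10+o(1)}$ for $j\ge1$.
- $\int\beta\,dt=S\delta^{o(1)}$ over any subinterval of $[0,T]$ containing some $[2\pi j-\rho,2\pi j+\rho]$.

### 4.4. Motion in the moving frame

Let $D=\{|y_1|\le e^{3\ell},\ 0<y_2\le4\}$. It lies within $2e^{-26\ell}$ of $(\gamma,0)$, and $\gamma\ge e^{-11\ell}$. The change of variables (12) multiplies velocities by at most $e^{31\ell}$ and velocity gradients by at most $e^{2\ell}$. By (11), particles in $D$ satisfy
$$\dot y=(-\beta y_2,0)+v(t,y).\tag{14}$$
Here the divergence-free field $v$ comes from $K*\omega'$ and from the Taylor remainder of $H$. The latter is $O(e^{-10\ell})$ in $C^1_y(D)$.

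The support of $\omega'$ has area at most $Cb^2L$, so $|K*\omega'|\le C\kappa b\sqrt L$. This field has log-Lipschitz constant $C\kappa$, and its second component vanishes on the $x_1$-axis. In $D$ we get
$$|\dot y_1|\le Ce^{2\ell},\qquad|v_2|\le C\kappa\ell.\tag{15}$$
Hence a particle that lies in $[-8L,8L]\times(0,3]$ at some time stays in $D$ throughout $[0,T]$. The waves stay in $\frac12\le y_2\le3$, and the tracer stays in $y_2\le5\delta^2$.

In $D$ we have $\omega_b=1$, and the waves are small, nonpositive and disjoint from the tracer. Therefore $f=(\omega-1)_+$ is exactly the tracer in $Q$ together with its copy in $-Q$. At time $T$ the tracer is smooth, with Lipschitz norm at most $Ce^{-48\ell}$ in $x$. This proves properties 1 and 2 of Proposition 4.

Let $\Pi(t,y)$ be the sum of the waves in $D$, extended oddly in $y_2$. Changing variables in the Biot–Savart law gives
$$v=K_\beta*\Pi+R,\qquad K_\beta(y)=\frac{(-\beta^2y_2,\ y_1)}{2\pi(y_1^2+\beta^2y_2^2)},\qquad\|R\|_{C^1(D)}\le Ce^{-10\ell}.\tag{16}$$
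Besides the Taylor remainder, $R$ contains two terms.

- The waves in $x_1<0$ have mass $O(e^{-52\ell})$ and lie at distance at least $\gamma$. In the $x$ variables they produce velocity $O(e^{-41\ell})$ and gradient $O(e^{-30\ell})$.
- The tracer has norm $O(e^{-48\ell})$ in a fixed Hölder space at all times, because the flow is uniformly Hölder. Its velocity is therefore $O(e^{-48\ell})$ in $C^1_x$.

Both are within the bound in (16).

Now use $\int_{\mathbb R}(y_1^2+\beta^2y_2^2)^{-1}dy_1=\pi/(\beta|y_2|)$. It gives $|v_1|\le C\kappa\beta$ in $D$. For $y_2\le\frac14$ we may differentiate the kernel, which gives
$$|\partial_1v_2|\le C\kappa/\beta,\qquad|\partial_1v_1|=|\partial_2v_2|\le C\kappa,\qquad|\partial_2v_1|\le C\kappa\beta.\tag{17}$$

Set
$$V=[-L,L]\times[\delta^2,2\delta^2],\qquad V'=[-2L,2L]\times[\tfrac12\delta^2,3\delta^2].$$
In $V'$ we have $|\dot y_1|\le C\delta^2\beta=o(L)$ and $|\dot y_2|=o(\delta^2)$. So trajectories starting in $V+[0,1]e_1$ remain in $V'$.

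### 4.5. The kicks

Along such a trajectory put $k(t)=\partial_1v_2(t,y(t))$. By (13) and (17),
$$|k|\le\kappa\delta^{-2}\ \text{ on }[0,T],\qquad|k|\le\kappa\delta^8\ \text{ off }\textstyle\bigcup_jI_j.\tag{18}$$

**Lemma 6.** Fix $c_1>0$. If $\ell$ is large and $|\cos y_1(t_j)|\ge c_1$, then $J_j=\int_{I_j}k\,dt$ satisfies $|J_j|\ge\kappa\delta^3$.

*Proof.* Let $t\in I_j$ and $\tau=\int_{t_j}^t\beta$, so that $|\tau|\le\delta^{-10}$.

Wave particles satisfy $\dot y_1\le-\beta/4$. For $i\ne j$, the $i$th wave has therefore moved horizontally by at least $S\delta^{o(1)}\gg L$ between times $t_i$ and $t$. It does not meet $\{|y_1|\le3L\}$.

For any particle in $D$, (14) gives $\frac d{dt}(y_1+\tau y_2)=v_1+\tau v_2=O(\kappa\delta^{-10})$ on $I_j$. Together with (15), this shows that for $|y_1|\le3L$ and $y_2>0$,
$$\Pi(t,y)=-\kappa\psi(y_2)\big(1+\cos(y_1+\tau y_2)\big)+O(\kappa^2\delta^{-10}),$$
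with the error supported in $\frac12\le y_2\le3$.

In (16), replace $\Pi$ by this main term for all $y_1\in\mathbb R$, extended oddly in $y_2$, and drop $R$. This changes $k$ by
$$O(\kappa^2\delta^{-10}/\beta+\kappa/L+e^{-10\ell})=O(\kappa\delta^8).$$
The function $\partial_x\frac{x}{2\pi(x^2+d^2)}$, $d>0$, has Fourier transform $\frac12|\xi|e^{-d|\xi|}$. Hence
$$k=-\kappa\sinh(\beta y_2)\int\psi(r)e^{-\beta r}\cos(y_1+\tau r)\,dr+O(\kappa\delta^8).\tag{19}$$

Split $I_j$ into the central interval where $1+\cos t\le\eta/2$ and two side intervals. By (13), $\beta\le\delta^{1/3}$ on the central interval. On each side interval, $\beta$ increases away from $t_j$ with $c\ell\le|\dot\beta|/\beta\le C\ell$, and passes through $[1,2]$. It follows that $|\tau|\le C\delta^{1/3}+C\beta/\ell$. Changing variables from $t$ to $\beta$ on the side intervals also gives
$$\int_{I_j}\beta e^{-\beta/2}dt\le\frac C\ell,\qquad\Lambda_j:=\int_{I_j}\beta\int\psi(r)e^{-\beta r}dr\,dt\ge\frac c\ell .$$

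On $I_j$ we have $y_1(t)=y_1(t_j)+O(|\tau|)$ and $y_2(t)=(1+o(1))y_2(t_j)=O(\delta^2)$. Since $r\ge1$ on the support of $\psi$, (19) becomes
$$k=-\kappa y_2(t_j)\Big[\cos y_1(t_j)\;\beta\!\int\psi(r)e^{-\beta r}dr+o(1)\,\beta e^{-\beta/2}\Big]+O(\kappa\delta^8).$$
Thus $J_j=-\kappa y_2(t_j)\Lambda_j\,(\cos y_1(t_j)+o(1))$, and $|J_j|\ge c\kappa\delta^2/\ell\ge\kappa\delta^3$. ∎

### 4.6. Stretching

**Lemma 7.** Along trajectories starting in $V+[0,1]e_1$,
$$\Big|\frac{\partial y_1(t)}{\partial y_1(0)}\Big|\le e^{(2N+1)\ell}\qquad(0\le t\le T).$$
If moreover $|J_j|\ge\kappa\delta^3$ for every $j$, then
$$\Big|\frac{\partial y_1(T)}{\partial y_1(0)}\Big|\ge e^{(2N-1)\ell}.$$

*Proof.* The velocity is $C^1$ in space near $V'$, so we may linearize (14). By (17), integrating factors of size $1+O(\kappa)$ remove the diagonal terms. Up to these factors, $\partial y(t)/\partial y_1(0)=(p,q)$, where
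$$\dot p=-\tilde\beta q,\qquad\dot q=\tilde kp,\qquad(p,q)(0)=(1,0),$$
with $\tilde\beta=(1+O(\kappa))\beta$ and $\tilde k=(1+O(\kappa))k$.

*Upper bound.* The quantity $\beta^{-1/2}|p|+\beta^{1/2}|q|$ has logarithmic derivative at most $\frac12|\dot\beta/\beta|+C$. By (13), the integral of this over $[0,T]$ is $(2N+5\eta+o(1))\ell$. Since $\beta(t)\le\delta^{o(1)}\beta(0)$, the upper bound follows.

*Lower bound.* We show that $L|q|\le|p|$ at time $T_{j-1}$ implies the same inequality at time $T_j$, together with
$$|p(T_j)|\ge\delta^{25}e^{2\ell}\,|p(T_{j-1})|.\tag{20}$$
This suffices, because $\delta^{25N}=e^{-\ell/4}$. Normalize $p(T_{j-1})=1$ and write $q_0=q(T_{j-1})$.

On $[T_{j-1},t_j]$,
$$p(t)=1-q_0\int_{T_{j-1}}^t\tilde\beta-\iint_{T_{j-1}<t'<t''<t}\tilde\beta(t'')\,\tilde k(t')\,p(t')\,dt'dt''.$$
The second term vanishes for $j=1$. For $j>1$ it is at most $L^{-1}S\delta^{10+o(1)}\le\delta^8$ in size. In the last term $\beta(t'')\le\delta^{o(1)}\beta(t')$, so the kernel is at most $\kappa\delta^{o(1)}$ by (17). Hence $p=1+O(\delta^8)$ on this interval. Using (18) and $|q_0|\le1/L\le\kappa\delta^6$, we get
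$$q(t)=\int_{T_{j-1}}^tk+O(\kappa\delta^6).\tag{21}$$

On $[t_j,T_j]$,
$$q(t)=q(t_j)+p(t_j)\int_{t_j}^t\tilde k-\iint_{t_j<t'<t''<t}\tilde k(t'')\,\tilde\beta(t')\,q(t')\,dt'dt''.$$
Here $\beta(t')\le\delta^{-10+o(1)}\beta(t'')$, so the kernel is at most $\delta^9$. Thus $|q|\le C\kappa\delta^{-2}$, and (21) remains valid up to $T_j$.

By (18) and (21), $q=(1+o(1))J_j$ on $[t_j+\rho,T_j]$. The integral of $\tilde\beta|q|$ over $[t_j,t_j+\rho]$ is $O(1)$. Therefore
$$p(T_j)=O(1)-(1+o(1))\,J_j\int_{t_j+\rho}^{T_j}\beta .$$
The last integral is $S\delta^{o(1)}\gg L$, and $L|J_j|\ge L\kappa\delta^3=\delta^{25}e^{2\ell}\gg1$. So $|p(T_j)|\ge2L|J_j|\ge L|q(T_j)|$, and (20) holds. ∎

### 4.7. Conclusion

The set $\{y\in V':|\cos y_1|<2c_1\}$ has area at most $Cc_1|V|$, and the flow preserves area in $y$. Fix $c_1>0$ small, depending only on $N$. Then the set $G$ of initial points in $V$ with $|\cos y_1(t_j)|\ge2c_1$ for all $j$ has area at least $|V|/2=L\delta^2\ge1$.

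Let $d=e^{-(2N+2)\ell}$ and $y\in G$, and follow the segment from $y$ to $y+de_1$. By the upper bound in Lemma 7, its horizontal extent never exceeds $e^{-\ell}$. So every point of it satisfies the hypothesis of Lemma 6 for every $j$.

The lower bound in Lemma 7 therefore holds along the whole segment, and by continuity the derivative has constant sign there. At time $T$ the endpoints lie in $V'$ and their first coordinates differ by at least $e^{-3\ell}$. At that time $f=e^{-80\ell}(3+y_1/L)$ on $V'$. Since $f$ is transported, its initial values at the two endpoints differ by at least $e^{-83\ell}/L\ge e^{-85\ell}$.

In the $x$ variables at time $0$, the shift $de_1$ is $h=bS^{-1/2}de_1$, so $|h|\le e^{-2N\ell}$. The set $G$ has area at least $b^2=e^{-60\ell}$ in these variables. Hence
$$\|f(0,\cdot+h)-f(0)\|_2^2\ge e^{-170\ell}e^{-60\ell}=e^{-230\ell}.$$
This is property 3. Proposition 4, and with it Theorem 2, is proved. ∎
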